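\documentclass[12pt]{article}
\usepackage[textwidth=500pt,textheight=650pt,centering]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\pair}[1]{\langle #1\rangle}
\newcommand{\trel}{\tau_{\rm rel}}
\newcommand{\tmix}{\tau_{\rm mix}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}

\title{Mixing time of the critical Ising model\\ on high-dimensional tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Glauber dynamics of the nearest-neighbour Ising model on the torus $(\Z/L\Z)^d$, with $V=L^d$ sites. For all sufficiently large $d$, we prove that the mixing time at the critical temperature is of order $V^{1/2}$ in continuous time, or $V^{3/2}$ single-site updates. This confirms a conjecture of Levin, Luczak and Peres. We also prove that the critical relaxation time is of order $V^{1/2}$ for every $d\ge7$. The proofs use a continuous form of the progressive Gaussian integration of the renormalisation group. The flow of the quartic term gives a one-sided bound on the fourth cumulant in arbitrary external fields, and this controls the constant mode down to the critical window.
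\end{abstract}

\section{Introduction and main results}

\subsection{Introduction}

A critical spin system that evolves by local updates is slow to reach equilibrium, and the renormalisation group predicts how slow. Above four dimensions, with periodic boundary conditions, the prediction is that the slowest degree of freedom is the total magnetisation, which diffuses in a quartic well \cite{NZ87}. On a torus of side $L$ and volume $V$, this takes a time of order $V^{1/2}$, much longer than the diffusive time $L^2$.

On the complete graph, where the magnetisation is itself a Markov chain, this picture is a theorem. Levin, Luczak and Peres \cite{LLP10} proved that the critical Glauber dynamics mixes after order $V^{3/2}$ updates, and the critical window was analysed in \cite{DLP09}. The final section of \cite{LLP10} contains two conjectures about the critical dynamics on the torus. The first is that the mixing time is polynomial. The second is that, above some dimension, it is $O(V^{3/2})$ updates. The second conjecture is the subject of this paper.

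For lattices, polynomial upper bounds were proved for $d=2$ by Lubetzky and Sly \cite{LS12}, and for $d\ge5$ by Bauerschmidt and Dagallier \cite{BD24}. The latter is the closest earlier work. It bounds the log-Sobolev constant in terms of the susceptibility, and gives a power which depends on the amplitude of the susceptibility and is not the predicted one. Critical dynamics has also been studied on trees \cite{DLP10}, on hierarchical lattices \cite{BB20}, and on sparse graphs at the tree threshold (see \cite{Pei26,PS26} and references there). For the equilibrium measure on the torus in dimensions $d\geq 5$, the critical susceptibility is known to be at least of order $V^{1/2}$ \cite{Pap06,LPS25}, and this gives the conjectured order as a lower bound. To our knowledge, a matching upper bound was not known in any dimension.

We prove the following, with each spin updated at rate one. Precise statements are in Section~\ref{sec:mr}.
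\begin{enumerate}
\item For large $d$, the mixing time at the critical point is of order $V^{1/2}$, both in total variation and in the uniform distance.
\item For $d\ge7$, the relaxation time at the critical point is of order $V^{1/2}$. The upper bound holds in every external field.
\end{enumerate}
Both statements are expected to hold for all $d\ge5$. Our proofs do not reach $d=5,6$, and we have not computed the dimension from which the first statement is proved.

\subsection{Definition of model}

Let $\Lambda=(\Z/L\Z)^d$ with $L\ge3$, and let $V=L^d$. For $u,v\in\R^\Lambda$ we write $(u,v)=\sum_xu_xv_x$ and $|u|^2=(u,u)$. The norms $\|u\|_q=(V^{-1}\sum_x|u_x|^q)^{1/q}$ are \emph{normalised}, and $\one$ is the constant vector with entries $1$. For $\beta\ge0$ and $h\in\R^\Lambda$, the Ising measure on $\{-1,1\}^\Lambda$ is
\begin{equation}
 \mu_{\beta,h}(\sigma)\propto\exp\Big(\beta\sum_{\{x,y\}}\sigma_x\sigma_y+(h,\sigma)\Big),
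\end{equation}
where the sum is over edges. We write $M=(\one,\sigma)$, and $\beta_c$ denotes the critical point on $\Z^d$.

In the \emph{Glauber dynamics}, each spin is resampled at rate one from its conditional law given the other spins. Let $P_\tau$ be the transition kernel at time $\tau$. With $\mu=\mu_{\beta,h}$, the Dirichlet form and the \emph{relaxation time} are
\begin{equation}
 \Ecal(F)=\sum_x\mu\big(\Var(F\mid\sigma_y,\,y\ne x)\big),
 \qquad
 \trel(\beta,h)=\sup_F\frac{\Var_\mu F}{\Ecal(F)} .
\end{equation}
The \emph{mixing time} $\tmix$ is the least $\tau$ for which $\max_\sigma\|P_\tau(\sigma,\cdot)-\mu\|_{\rm TV}\le\frac14$. The discrete-time dynamics resamples one uniformly chosen spin at each step.

\bigskip\noindent\emph{Asymptotic notation.}
Constants $c,C>0$ depend only on $d$, and may change from line to line unless they carry a subscript. We write $\|X\|_{L^p}$ for the norm of a random variable, and $X_t^*$ for the running maximum of $|X|$. Inequalities between vectors or matrices are entrywise.

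\subsection{Main results}\label{sec:mr}

\subsubsection{Mixing time}

\begin{theorem}\label{thm:mix}
There exists $d_0$ such that, for $d\ge d_0$, $L\ge3$, $\beta=\beta_c$ and $h=0$,
\begin{equation}
 cV^{1/2}\le\tmix\le CV^{1/2}.
\end{equation}
Moreover, for $\epsilon\in(0,\frac12]$ and $\tau\ge CV^{1/2}\log\epsilon^{-1}$,
\begin{equation}\label{e:unif}
 \max_{\sigma,\sigma'}\Big|\frac{P_\tau(\sigma,\sigma')}{\mu(\sigma')}-1\Big|\le\epsilon .
\end{equation}
The mixing time of the discrete-time dynamics lies between $cV^{3/2}$ and $CV^{3/2}$.
\end{theorem}

The last statement is the conjecture of \cite{LLP10}. There is no logarithmic factor, whereas even an optimal log-Sobolev constant would only give the bound $V^{1/2}\log V$. The proof therefore has to use the fact that the restoring force of a quartic well grows faster than linearly.

\subsubsection{Relaxation time}

\begin{theorem}\label{thm:rel}
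Let $d\ge7$. For $L\ge3$, $\beta\in[0,\beta_c]$ and $h\in\R^\Lambda$,
\begin{equation}
 \trel(\beta,h)\le\frac{C}{\beta_c-\beta+V^{-1/2}},
 \qquad
 \trel(\beta,0)\ge\frac{c}{\beta_c-\beta+V^{-1/2}} .
\end{equation}
\end{theorem}

In particular, for $d\geq d_0$ the critical mixing and relaxation times have the same order, so there is no cutoff.

\subsection{The renormalisation group approach}

Our approach resembles the method of Bauerschmidt, Brydges and Slade \cite{BBS14} for the $|\varphi|^4$ model. They integrate a Gaussian covariance one finite-range piece at a time, and follow the quadratic and quartic terms of the effective potential. After a change of variables, the quartic coupling decreases at each step by a bubble term, and the torus enters only at the last scale. Our flow has a similar structure, with infinitesimal pieces. The theorems of \cite{BBS14} require a small coupling constant and are not applied here.

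The use of such flows to prove functional inequalities is due to Bauerschmidt and Bodineau \cite{BB20,BB21}. The flow in the inverse temperature, combined with the correlation inequality of Ding, Song and Sun \cite{DSS23}, comes from \cite{BD24}. We write it as a stochastic localisation \cite{Eld13,CE22}. Our main object is the derivative $J$ of the flow with respect to its initial field, which also appears in \cite{MS24,KL25}. The argument of \cite{BD24} amounts to bounding $J$ along the worst path of the flow, and this loses a power of $V$.

We estimate moments of $J$ instead. Its fluctuations are driven by the third cumulant of the spins, in a random field of both signs. A tree diagram bound for this cumulant (Lemma~\ref{lem:tree}) is enough for length scales up to $L$, but it is too weak in the critical window. There we use the flow of the quartic term. It bounds the fourth cumulant from below in terms of $J$ (Lemma~\ref{lem:flow}), and interpolation with the second cumulant then gives a better bound on the third (Lemma~\ref{lem:interp}). The resulting system of estimates closes because the effective coupling constant of the constant mode is small outside the window.

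Section~\ref{sec:method} sets up the flow, Section~\ref{sec:J} contains the estimates on $J$, and Section~\ref{sec:pf} proves the theorems. Equilibrium estimates are deferred to Appendix~\ref{app}.

\section{Elements of renormalisation group approach}\label{sec:method}

From now on $d\ge7$. We assume that $L$ is large. The remaining finitely many $L$ only affect the constants (for Theorem~\ref{thm:rel}, use \eqref{e:apriori} in place of Proposition~\ref{prop:J}).

\subsection{Equilibrium estimates}

Let $T=\beta_c$, and let $\nu_{t,h}=\mu_{\beta_c-t,h}$ for $t\in[0,T]$. We call $t$ the \emph{level}. It corresponds to the length $t^{-1/2}$, so the side of the torus corresponds to
\begin{equation}
 t_L=L^{-2}.
\end{equation}
For a given Ising measure, $\Sigma$ is the covariance matrix of $\sigma$, and $\kappa_k(u_1,\dots,u_k)$ is the joint cumulant of the variables $(u_i,\sigma)$. We write $\kappa_k(u)$ when all arguments equal $u$. A vertex as an argument stands for its indicator function, and a dot denotes a free vertex.

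Let $G_t$ be the covariance matrix of $\nu_{t,0}$, and let $\chi_t$ be its row sum. By the FKG inequality, \cite[Corollary~1.3]{DSS23} and Griffiths' inequality, the Ising model at level $t$ on any subgraph of $\Lambda$, in any real external field, obeys
\begin{equation}\label{e:DSS}
 0\le\Sigma(x,y)\le G_t(x,y).
\end{equation}

Let $R$ be the matrix from vertices to edges given by $(Ru)_{\{x,y\}}=u_x+u_y$, and let $A=R^\top R$. Then $A$ is $2d$ times the identity plus the adjacency matrix. Its entries are nonnegative, $A\one=4d\one$, and $|Ru|^2\le4d|u|^2$. The next proposition is proved in Appendix~\ref{app}.

\begin{prop}\label{prop:eq}
(i) For $t\in[0,T]$, $\chi_t\le C/(t+V^{-1/2})$.

\noindent(ii) For $t\in(0,T]$, $G_t(x,y)\le S(x,y)+C/(tV)$, where $S(x,y)=C(1+|x-y|)^{2-d}$. The row sums of $S$ are at most $CL^2$.

\noindent(iii) Let $\Box_t$ be the diagonal entry of the matrix power $G_t^4$. Then
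\[
 \sum_yG_0(x,y)^2\le C,\qquad\int_{t_L}^T\Box_t\,dt\le C .
\]
(iv) If $\sigma,\sigma'$ are independent with law $\nu_{0,0}$ and $0\le\lambda\le cL^{-2}$, then $\E e^{\lambda(\sigma,A\sigma')}\le Ce^{CV\lambda^2}$.

\noindent(v) If $d$ is sufficiently large, then $4d\chi_t\le3/t$ for $t\in(0,T]$.
\end{prop}

We fix $d_0>120$ such that (v) holds for all $d\ge d_0$.

\subsection{Progressive integration}

Since $|R\sigma|^2=2dV+2\sum_{\{x,y\}}\sigma_x\sigma_y$, the partition function at level $s$ is, up to a constant, the convolution of the one at level $t>s$ with a Gaussian field of covariance $(t-s)A$. We use the following pathwise form of this decomposition.

Given $(s,h)$, let $\sigma$ have law $\nu_{s,h}$, let $B$ be an independent Brownian motion indexed by edges, and set
\begin{equation}
 Y_t=(t-s)R\sigma+B_{t-s},\qquad h_t=h+R^\top Y_t\qquad(s\le t\le T).
\end{equation}
We denote the expectation by $\E_{s,h}$ and the filtration of $Y$ by $\Fcal_t$. By Bayes' formula, the law of $\sigma$ given $\Fcal_t$ is $\nu_{t,h_t}$. We write $\pair{\cdot}_t$, $\Cov_t$, $\Sigma_t$, $\kappa_{k,t}$ for quantities computed in this measure. Given $\Fcal_t$, the future is the same process started from $(t,h_t)$. At level $T$, the measure is a product measure.

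The process $W_t=Y_t-\int_s^tR\pair{\sigma}_r\,dr$ is a Brownian motion, and for each function $F$ of the spins (see \cite{CE22}),
\begin{equation}\label{e:filter}
 d\pair{F}_t=(R\Cov_t(F,\sigma),dW_t).
\end{equation}
All integrands below are bounded for fixed $L$, so all local martingales are martingales.

\subsection{Change of variables and flow of cumulants}

Define matrices $J_{s,t}$ by
\begin{equation}
 \partial_tJ_{s,t}=A\Sigma_tJ_{s,t},\qquad J_{s,s}={\rm Id}.
\end{equation}
Then $J_{s,t}=J_{r,t}J_{s,r}$ for $s\le r\le t$. By \eqref{e:DSS}, the entries of $J_{s,t}$ are nonnegative and, for $q\in[1,\infty]$,
\begin{equation}\label{e:apriori}
 \|J_{s,t}u\|_q\le\exp\Big(4d\int_s^t\chi_r\,dr\Big)\|u\|_q .
\end{equation}
For $d\ge d_0$, the exponential is at most $(t/s)^3$. Our goal is to replace $t^3/s^3$ by $t/s$.

The change of test function from $u$ to $J_{s,t}u$ removes the terms linear in $\kappa_4$ from the flow of $\kappa_4$. What remains is a square, which is the counterpart of the bubble term in \cite{BBS14}.

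\begin{lemma}\label{lem:flow}
Let $u\in\R^\Lambda$ and $f_t=J_{s,t}u$.

\noindent(i) For every $F$, $(f_t,\Cov_t(F,\sigma))$ is a martingale. In particular, so is $N_t=\Sigma_tf_t$, and
\begin{equation}\label{e:dN}
 dN_t(x)=(R\kappa_{3,t}(f_t,x,\cdot),dW_t),\qquad f_t=u+A\int_s^tN_r\,dr .
\end{equation}
(ii) The fourth cumulant under $\nu_{s,h}$ obeys
\begin{equation}\label{e:quartic}
 \kappa_{4,s}(u)=\E_{s,h}\kappa_{4,T}(f_T)+3\,\E_{s,h}\int_s^T|R\kappa_{3,t}(f_t,f_t,\cdot)|^2dt
 \ge-2V\,\E_{s,h}\|f_T\|_4^4 .
\end{equation}
\end{lemma}

\begin{proof}
For a fixed function $g$ of the spins, let $\Delta_t=\pair{\sigma e^g}_t/\pair{e^g}_t-\pair{\sigma}_t$. By \eqref{e:filter} and It\^o's formula,
\[
 d\log\pair{e^g}_t=(R\Delta_t,dW_t)-\tfrac12|R\Delta_t|^2dt .
\]
Take $g=aF+b(f,\sigma)$ with $f$ fixed. The coefficient of $ab$ shows that $(f,\Cov_t(F,\sigma))$ has drift $-(A\Sigma_tf,\Cov_t(F,\sigma))$, and for $F=\sigma_x$ it gives the martingale part in \eqref{e:dN}. When $f$ is replaced by the differentiable process $f_t$, its derivative $A\Sigma_tf_t$ cancels the drift. This proves (i).

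Next take $g=b(f,\sigma)$, so that
\[
 \Delta_t=b\Sigma_tf+\tfrac12b^2\kappa_{3,t}(f,f,\cdot)+\tfrac16b^3\kappa_{4,t}(f,f,f,\cdot)+O(b^4).
\]
The coefficient of $b^4$ shows that $\kappa_{4,t}(f)$ has drift
\[
 -3|R\kappa_{3,t}(f,f,\cdot)|^2-4\kappa_{4,t}(f,f,f,A\Sigma_tf).
\]
The derivative of $f_t$ cancels the second term, and this gives the equality in \eqref{e:quartic}. At level $T$ the spins are independent, and a spin with mean $m$ has fourth cumulant $-2(1-m^2)(1-3m^2)\ge-2$. This gives the inequality.
\end{proof}

\subsection{Two bounds on the third cumulant}

The first bound holds for fields of arbitrary sign. The recursion in its proof is a continuous variant of that of Weitz \cite{Wei06}.

\begin{lemma}\label{lem:tree}
Under $\nu_{t,h}$, for every $h\in\R^\Lambda$,
\begin{equation}\label{e:tree}
 |\kappa_3(x,y,z)|\le2\sum_wG_t(x,w)G_t(w,y)G_t(w,z).
\end{equation}
\end{lemma}

\begin{proof}
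Let $G=G_t$ and $\beta=\beta_c-t$. We show that, on every induced subgraph and in every field,
\begin{equation}\label{e:treeind}
 |\kappa_3(x,y,z)|\le2\sum_w\Sigma(x,w)G(w,y)G(w,z).
\end{equation}
This suffices by \eqref{e:DSS}. We use induction on the number of vertices. Let $m_x=\pair{\sigma_x}$, and let
\[
 I_{xy}=\tfrac12\big(\pair{\sigma_y\mid\sigma_x=1}-\pair{\sigma_y\mid\sigma_x=-1}\big),
\]
so that $\Sigma(x,y)=(1-m_x^2)I_{xy}$. The quantity $I_{xy}$ does not depend on $h_x$. Choosing $h_x$ so that $m_x=0$, we see from \eqref{e:DSS} that $0\le I_{xy}\le G(x,y)$.

For $a\in[-1,1]$, let a superscript $a$ refer to the model in which $x$ is deleted and $a\beta$ is added to the field at each neighbour of $x$. Interpolation in $a$ gives, for $y\ne x$,
\begin{equation}\label{e:rec}
 I_{xy}=\frac\beta2\int_{-1}^1\sum_{x'\sim x}\Sigma^a(x',y)\,da .
\end{equation}
We differentiate $\Sigma(x,y)=(1-m_x^2)I_{xy}$ with respect to $h_z$, and obtain
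\[
 \kappa_3(x,y,z)=-2m_x(1-m_x^2)I_{xy}I_{xz}
 +(1-m_x^2)\frac\beta2\int_{-1}^1\sum_{x'\sim x}\kappa_3^a(x',y,z)\,da,
\]
where the second term is absent if $x\in\{y,z\}$. The first term is bounded in absolute value by the term $w=x$ of \eqref{e:treeind}. By the induction hypothesis and \eqref{e:rec} with $y=w$, the second is bounded by the sum of the terms $w\ne x$.
\end{proof}

The second bound needs only a lower bound on $\kappa_4$, which is what \eqref{e:quartic} provides.

\begin{lemma}\label{lem:interp}
Fix a level $t$, a norm $\|\cdot\|_*$ on $\R^\Lambda$, and $a,b>0$. Suppose that $\kappa_2(u)\le b\|u\|_*^2$ and $\kappa_4(u)\ge-a\|u\|_*^4$ for all $u$ and all fields $h$. Then, in every field,
\[
 |\kappa_3(u_1,u_2,u_3)|\le7\sqrt{ab}\,\|u_1\|_*\|u_2\|_*\|u_3\|_* .
\]
\end{lemma}

\begin{proof}
Let $\|u\|_*=1$, and let $q(\lambda)$ be $\kappa_2(u)$ in the field $h+\lambda u$. Then $0\le q\le b$ and $q''\ge-a$, so $b\ge\lambda q'(0)-\frac12a\lambda^2$ for all real $\lambda$. Hence $|\kappa_3(u)|=|q'(0)|\le\sqrt{2ab}$. Polarisation of a symmetric trilinear form costs at most a factor $\frac92$.
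\end{proof}

\section{Estimates on renormalisation group flow}\label{sec:J}

We use the Burkholder--Davis--Gundy inequality in the following form. For a continuous martingale $\Mcal$ started at $0$, with quadratic variation $[\Mcal]$, and for $p\ge2$,
\begin{equation}\label{e:BDG}
 \|\Mcal_t^*\|_{L^p}^2\le Cp\,\|[\Mcal]_t\|_{L^{p/2}} .
\end{equation}
Since $J_{s,t}$ has nonnegative entries, it is enough to bound $J_{s,t}u$ for $u\ge0$.

\subsection{Scales up to the side of the torus}

\begin{lemma}\label{lem:short}
For $s\in[t_L,T]$, $q\in\{2,4\}$ and all $h,u$,
\begin{equation}\label{e:short}
 \E_{s,h}\|J_{s,T}u\|_q^q\le Cs^{-q}\|u\|_q^q .
\end{equation}
If $d\ge d_0$ and $2\le p\le VL^{-16}$, then, under $\E_{t_L,h}$,
\begin{equation}\label{e:shortp}
 \big\|\,\|J_{t_L,T}\one\|_2\big\|_{L^p}\le CL^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $u\ge0$, and let $f_t,N_t$ be as in Lemma~\ref{lem:flow}. Let $\gamma_t(x)$ be the time derivative of the quadratic variation of $N_t(x)$. Write $G=G_t$ and $\phi=Gf_t$. By \eqref{e:dN} and \eqref{e:tree}, and since $2\phi_w\phi_{w'}\le\phi_w^2+\phi_{w'}^2$,
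\[
 \gamma_t(x)\le16d\sum_{w,w'}G(x,w)G(x,w')\,G^2(w,w')\,\phi_w\phi_{w'}
 \le16d\sum_wG(x,w)\,G^3(x,w)\,\phi_w^2 .
\]
Here $G^2,G^3$ are matrix powers. The kernel in the last sum is symmetric with row sum $\Box_t$. Therefore $\|\gamma_t\|_{q/2}\le C\Box_t\chi_t^2\|f_t\|_q^2$.

Let $X_t=\|N_t\|_q^q$ and $\alpha=s^{-q}\|u\|_q^q$, so that $X_s\le C\alpha$. By \eqref{e:dN}, the bound $\chi_t\le C/t$ and Jensen's inequality,
\begin{equation}\label{e:fX}
 (\chi_t\|f_t\|_q)^q\le C\Big(\alpha+\frac1t\int_s^tX_r\,dr\Big).
\end{equation}
By It\^o's formula and H\"older's inequality, the drift of $X_t$ is at most $CX_t^{1-2/q}\|\gamma_t\|_{q/2}$. With Young's inequality, this gives
\begin{equation}\label{e:X}
 X_t\le C\alpha+\Mcal_t+C\int_s^t\Box_r\Big(\alpha+X_r+\frac1r\int_s^rX_{r'}\,dr'\Big)dr,
\end{equation}
where $\Mcal$ is the martingale part of $X$. We take expectations and apply Gronwall's lemma to $\sup_{r\le t}\E X_r$. By Proposition~\ref{prop:eq}(iii), $\E X_t\le C\alpha$ for all $t$. Since $\chi_T=1$, \eqref{e:short} follows from \eqref{e:fX}.

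Now let $s=t_L$, $u=\one$ and $q=2$, so that $\alpha=L^4$. Gronwall's lemma applied pathwise to \eqref{e:X} gives $X_T^*\le C(L^4+\Mcal_T^*)$. Here
\[
 d\Mcal_t=2V^{-1}(R\kappa_{3,t}(f_t,N_t,\cdot),dW_t).
\]
By \eqref{e:apriori}, $\|f_t\|_\infty\le t^3L^6$, so \eqref{e:tree} gives
\[
 \|\kappa_{3,t}(f_t,N_t,\cdot)\|_\infty\le2\chi_t^4\|f_t\|_\infty^2\le CL^{12}.
\]
Thus $[\Mcal]_T\le CL^{24}/V$. By \eqref{e:BDG}, $\|\Mcal_T^*\|_{L^p}\le CL^{12}\sqrt{p/V}\le CL^4$. With \eqref{e:fX}, this proves \eqref{e:shortp}.
\end{proof}

\subsection{The constant mode}

At levels below $t_L$, the growth of $J$ is carried by the constant vector, in the following sense. Let $Q=e^{t_LAS}$. This matrix is symmetric, its entries are nonnegative, and its row sums are at most $C$.

\begin{lemma}\label{lem:const}
For $0<s\le t\le t_L$ and $u\ge0$,
\begin{align}
 J_{s,T}u&\le J_{t_L,T}Qu+C\|u\|_1\int_s^{t_L}J_{r,T}\one\,\frac{dr}r,\label{e:duh}\\
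 \|J_{s,t}\one\|_\infty&\le C+C\int_s^t\|J_{s,r}\one\|_1\,\frac{dr}r .\label{e:harn}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{e:DSS} and Proposition~\ref{prop:eq}(ii), for $g\ge0$,
\begin{equation}\label{e:split}
 \Sigma_rg\le Sg+Cr^{-1}\|g\|_1\one .
\end{equation}
Let $g_r=e^{(r-s)AS}u$, so that $0\le g_r\le Qu$ for $r\le t_L$. Since $\partial_rJ_{r,T}=-J_{r,T}A\Sigma_r$,
\[
 \partial_r(J_{r,T}g_r)=J_{r,T}A(S-\Sigma_r)g_r\ge-Cr^{-1}\|u\|_1J_{r,T}\one .
\]
Integration over $[s,t_L]$ gives \eqref{e:duh}. For $f_r=J_{s,r}\one$, \eqref{e:split} gives $\|\partial_rf_r\|_\infty\le CL^2\|f_r\|_\infty+Cr^{-1}\|f_r\|_1$. Since $t_LL^2=1$, \eqref{e:harn} follows from Gronwall's lemma.
\end{proof}

For $0<s\le t_L$, define
\begin{equation}
 \Theta_s=\max\Big\{1,\ \sup_{s\le r\le t_L}\sup_h\,r^4\,\E_{r,h}\|J_{r,T}\one\|_4^4\Big\}.
\end{equation}
This is nonincreasing in $s$, and finite by \eqref{e:apriori}. The next lemma bounds the third cumulant in terms of $\Theta$. The tree bound alone would give $t^{-6}$ on the right-hand side.

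\begin{lemma}\label{lem:cubic}
For $0<t\le t_L$ and all $h,f$, under $\nu_{t,h}$,
\begin{equation}\label{e:cubic}
 \|\kappa_3(f,\one,\cdot)\|_2^2\le C\Theta_t\big(t^{-5}+L^{8/3}t^{-4}\big)\|f\|_\infty^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\|u\|_*=\|u\|_2+tL^2\|u\|_4$. We apply Minkowski's inequality to \eqref{e:duh}, and use the Markov property, \eqref{e:short} and the definition of $\Theta_t$. For all $u$ and $h$, this gives
\[
 \big(\E_{t,h}\|J_{t,T}u\|_4^4\big)^{1/4}\le CL^2\|u\|_4+C\Theta_t^{1/4}t^{-1}\|u\|_1\le C\Theta_t^{1/4}t^{-1}\|u\|_* .
\]
By \eqref{e:quartic}, $\kappa_4(u)\ge-CV\Theta_tt^{-4}\|u\|_*^4$. By \eqref{e:DSS}, $\kappa_2(u)\le CVt^{-1}\|u\|_*^2$. Lemma~\ref{lem:interp} therefore gives
\begin{equation}\label{e:trilin}
 |\kappa_3(u_1,u_2,u_3)|\le CV\Theta_t^{1/2}t^{-5/2}\|u_1\|_*\|u_2\|_*\|u_3\|_* .
\end{equation}

Let $\|f\|_\infty=1$, $k=\kappa_3(f,\one,\cdot)$ and $\rho=\|k\|_2$. Then $\|f\|_*$ and $\|\one\|_*$ are at most $2$. By \eqref{e:tree}, $\|k\|_\infty\le Ct^{-3}$, and hence $\|k\|_4\le C\rho^{1/2}t^{-3/2}$. Since $V\rho^2=\kappa_3(f,\one,k)$, \eqref{e:trilin} gives
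\[
 \rho^2\le C\Theta_t^{1/2}\big(t^{-5/2}\rho+L^2t^{-3}\rho^{1/2}\big).
\]
Thus either $\rho^2\le C\Theta_tt^{-5}$ or $\rho^2\le C\Theta_t^{2/3}L^{8/3}t^{-4}$.
\end{proof}

We now close the estimates. In the bound below, $(Vs^2)^{-1}$ is the effective coupling constant of the constant mode.

\begin{prop}\label{prop:boot}
There is a constant $K\ge2$ such that, with $t_*=KV^{-1/2}$, we have $\Theta_{t_*}\le C$. Moreover, for $s\in[t_*,t_L]$, $p\ge2$ and all $h$, under $\E_{s,h}$,
\begin{equation}\label{e:boot}
 \big\|\,\|J_{s,t_L}\one\|_\infty\big\|_{L^p}\le C\,\frac{t_L}s\,\exp\Big(Cp\Big(\frac1{Vs^2}+\frac{L^{8/3}}{Vs}\Big)\Big).
\end{equation}
\end{prop}

\begin{proof}
For $0<s\le t_L$, set
\[
 w(t)=V^{-1}\big(t^{-3}+L^{8/3}t^{-2}\big),\qquad I(s)=\int_s^{t_L}\Theta_tw(t)\,dt .
\]
Let $f_t=J_{s,t}\one$ and $b_t=V^{-1}(\one,N_t)$. Then $b$ is a nonnegative martingale, $b_s\le C/s$, and $\|f_t\|_1=1+4d\int_s^tb_r\,dr$. Let $Z_t=s^{-1}+b_t^*$. By \eqref{e:harn},
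\begin{equation}\label{e:fZ}
 \|f_t\|_\infty\le C\big(1+\log(t/s)+tb_t^*\big)\le CtZ_t .
\end{equation}
By \eqref{e:dN}, \eqref{e:cubic} and \eqref{e:fZ},
\[
 \frac{d[b]_t}{dt}\le\frac{4d}V\|\kappa_{3,t}(f_t,\one,\cdot)\|_2^2\le C\Theta_tw(t)Z_t^2 .
\]
Thus \eqref{e:BDG} and Minkowski's inequality give
\[
 \|Z_t\|_{L^p}^2\le Cs^{-2}+Cp\int_s^t\Theta_rw(r)\|Z_r\|_{L^p}^2\,dr .
\]
By Gronwall's lemma and \eqref{e:fZ},
\begin{equation}\label{e:preboot}
 \big\|\,\|J_{s,t_L}\one\|_\infty\big\|_{L^p}\le C\,\frac{t_L}s\,e^{CpI(s)} .
\end{equation}

Positivity of the entries of $J$ implies that
\begin{equation}\label{e:factor}
 J_{s,T}\one\le\|J_{s,t_L}\one\|_\infty\,J_{t_L,T}\one .
\end{equation}
We condition on $\Fcal_{t_L}$, and use \eqref{e:short} and \eqref{e:preboot} with $q=p=4$. Since $I$ is nonincreasing, we obtain $\Theta_s\le C_1e^{C_1I(s)}$ for a constant $C_1\geq 1$.

The function $I$ is locally absolutely continuous, with $I(t_L)=0$ and $-I'=\Theta w\le C_1e^{C_1I}w$. Hence
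\[
 1-e^{-C_1I(s)}\le C_1^2\int_s^{t_L}w(t)\,dt\le C_1^2\Big(\frac1{Vs^2}+\frac{L^{8/3}}{Vs}\Big).
\]
For $s\ge KV^{-1/2}$ the right-hand side is at most $2C_1^2/K$, because $L^{8/3}\le V^{1/2}$. We take $K=4C_1^2$. Then $e^{C_1I(s)}\le2$ and $\Theta_s\le2C_1$ for $s\in[t_*,t_L]$. Insertion of the latter bound into the definition of $I(s)$ in \eqref{e:preboot} gives \eqref{e:boot}.
\end{proof}

\subsection{Bounds on $J$}

Let $t_\circ=L^{-12}$. For $d\ge d_0$ and large $L$, we have $t_*<t_\circ<t_L$.

\begin{prop}\label{prop:J}
(i) For $t\in[0,T]$ and all $h,u$,
\[
 \E_{t,h}|J_{t,T}u|^2\le C(t+V^{-1/2})^{-2}|u|^2 .
\]
(ii) Let $d\ge d_0$, $s\in[t_*,t_\circ]$ and $p=Vs^2$. For $t\in[s,T]$ and all $h,u$, under $\E_{t,h}$,
\[
 \big\|\,|J_{t,T}u|\,\big\|_{L^p}\le C(t^{-1}+L^6)|u| .
\]
\end{prop}

\begin{proof}
For $0<t\le t_L$, since $\|u\|_1\le V^{-1/2}|u|$, \eqref{e:duh} gives, for $u\ge0$,
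\begin{equation}\label{e:duh2}
 |J_{t,T}u|\le|J_{t_L,T}Qu|+C|u|\int_t^{t_L}\|J_{r,T}\one\|_2\,\frac{dr}r .
\end{equation}

(i) For $t\ge t_L$ this is \eqref{e:short}. For $t\in[t_*,t_L]$, the first term of \eqref{e:duh2} has $L^2$ norm at most $CL^2|u|$, by \eqref{e:short}. The second has $L^2$ norm at most $C|u|\int_t^{t_L}r^{-2}dr$, since $\Theta_{t_*}\le C$. For $t<t_*$, write $J_{t,T}=J_{t_*,T}J_{t,t_*}$. The second factor is $\Fcal_{t_*}$-measurable, and its norm is at most $e^{4dt_*\chi_0}\le C$.

(ii) For $t\ge t_L$, \eqref{e:apriori} gives the bound $CL^6|u|$. For $t<t_L$, it gives the same bound on the first term of \eqref{e:duh2}. For $r\in[s,t_L]$, the argument of the exponential in \eqref{e:boot} at level $r$ is at most $C(1+L^{8/3}s)\le C$. Also $p\le VL^{-24}$. By \eqref{e:factor}, \eqref{e:boot} and \eqref{e:shortp}, the $L^p$ norm of $\|J_{r,T}\one\|_2$ is therefore at most $C/r$. Integration over $r$ completes the proof.
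\end{proof}

\section{Proof of main results}\label{sec:pf}

For a function $F$ of the spins, we write $F_t=\pair{F}_t$ and $v_t=\Cov_t(F,\sigma)$. By Lemma~\ref{lem:flow}(i), for every $u$,
\begin{equation}\label{e:vrep}
 (u,v_t)=\E\big[(J_{t,T}u,v_T)\mid\Fcal_t\big].
\end{equation}

\subsection{Proof of Theorem~\ref{thm:rel}: relaxation time}

\begin{proof}[Proof of Theorem~\ref{thm:rel}]
Start the flow at $s=\beta_c-\beta$ in the field $h$. By \eqref{e:filter},
\begin{equation}\label{e:var}
 \Var_{\mu_{\beta,h}}F=\int_s^T\E|Rv_t|^2dt+\E\Var_TF .
\end{equation}
At level $T$ the spins are independent with variance at most $1$, so $|v_T|^2\le\Var_TF$. By \eqref{e:vrep}, the Cauchy--Schwarz inequality and Proposition~\ref{prop:J}(i),
\[
 \E|v_t|^2\le C(t+V^{-1/2})^{-2}\,\E\Var_TF .
\]
The Efron--Stein inequality bounds $\E\Var_TF$ by $\sum_x\E\Var(F\mid\Fcal_T,\sigma_y,y\ne x)$. Removing $\Fcal_T$ from the conditioning can only increase this sum, so $\E\Var_TF\le\Ecal(F)$. Integration in \eqref{e:var} gives the upper bound.

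For the lower bound, $\Ecal(M)\le V$ implies that $\trel(\beta,0)\ge\chi_s$. It is proved in \cite{LPS25} that, for $d>4$, a suitable constant $C$ and large $L$, the torus susceptibility at $\beta_c-CV^{-1/2}$ is at least $cV^{1/2}$ (see also \cite{Pap06}). By Griffiths' inequality, $\chi_0\ge cV^{1/2}$. The Lebowitz inequality gives $|\partial_t\chi_t|\le2d\chi_t^2$. Hence $\chi_s^{-1}\le CV^{-1/2}+2ds$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:mix}: mixing time}

In this section $d\ge d_0$, $\mu=\nu_{0,0}$, and the flow starts at $(0,0)$. For a positive random variable $X$, we write $\Ent X=\E X\log X-\E X\log\E X$. We split the entropy of $F$ at a level $s$, and bound the two parts separately.

\subsubsection{Entropy at levels above $s$}

\begin{lemma}\label{lem:LS}
For $F>0$ and $s\in[t_*,t_\circ]$,
\begin{equation}\label{e:LS}
 \Ent_\mu F-\Ent F_s\le C\min\Big\{\frac1s\Big(\frac{\max F}{\min F}\Big)^{2/(Vs^2)},\ \frac1{s^5}\Big\}\,\Ecal(\sqrt F).
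\end{equation}
\end{lemma}

\begin{proof}
By \eqref{e:filter} and It\^o's formula,
\begin{equation}\label{e:ent}
 \Ent_\mu F-\Ent F_s=\frac12\int_s^T\E\frac{|Rv_t|^2}{F_t}\,dt+\E\Ent_TF,
\end{equation}
where $\Ent_T$ is the entropy under $\pair{\cdot}_T$. Let $\phi=\sqrt F$, let $\phi_x^\pm$ be $\phi$ with $\sigma_x$ set to $\pm1$, and let $D=\sum_x(\phi_x^+-\phi_x^-)^2$. The single-site conditional probabilities of $\mu$ are bounded below, so $\E\pair{D}_T=\mu(D)\le C\Ecal(\phi)$. The log-Sobolev inequality for products of two-point measures gives $\Ent_TF\le\frac12\pair{D}_T$. This bounds the last term of \eqref{e:ent}.

Let $\pi_\pm$ be the probability that $\sigma_x=\pm1$ at level $T$. Then
\[
 v_T(x)=2\pi_+\pi_-\pair{(\phi_x^+-\phi_x^-)(\phi_x^++\phi_x^-)}_T,
 \qquad
 \pi_+\pi_-\pair{(\phi_x^++\phi_x^-)^2}_T\le F_T,
\]
and hence $|v_T|^2\le F_T\pair{D}_T$. By \eqref{e:vrep} and the Cauchy--Schwarz inequality,
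\begin{equation}\label{e:fisher}
 \frac{|v_t|^2}{F_t}\le\sup_{|u|=1}\frac{\E[F_T|J_{t,T}u|^2\mid\Fcal_t]}{F_t}\ \pair{D}_t .
\end{equation}
By \eqref{e:apriori}, the supremum is at most $Ct^{-6}$. Integration over $t$ gives the second bound in \eqref{e:LS}.

For the first bound, let $p=Vs^2\ge4$, and let $q$ be the exponent conjugate to $p/2$. The conditional $L^q$ norm of $F_T$ is at most $F_t(\max F/F_t)^{2/p}$. By H\"older's inequality and Proposition~\ref{prop:J}(ii), the supremum in \eqref{e:fisher} is at most
\[
 C(t^{-1}+L^6)^2(\max F/\min F)^{2/p}.
\]
Finally, $\int_s^T(t^{-1}+L^6)^2dt\le C/s$ because $s\le L^{-12}$.
\end{proof}

\subsubsection{Entropy at levels below $s$}

The next lemma is where the quartic confinement of the magnetisation is used, through Proposition~\ref{prop:eq}(iv).

\begin{lemma}\label{lem:defect}
There is a constant $C_2$ such that, if $0<s\le t_\circ$ and $0<F\le e^b\mu(F)$, then
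\[
 \Ent F_s\le\mu(F)\Big(\frac b{64}+C_2(1+Vs^2)\Big).
\]
\end{lemma}

\begin{proof}
We may assume that $\mu(F)=1$. Let $\mathbb P$ and $\mathbb Q$ be the laws of $sR\sigma+B_s$ when $\sigma$ has law $\mu$ and $F\mu$, respectively. Let $\mathbb G$ be the law of $B_s$. Then $d\mathbb P/d\mathbb G=\ell_s$, where
\[
 \ell_s(y)=\mu\big(e^{(y,R\sigma)-\frac s2|R\sigma|^2}\big).
\]
With $\mathsf H$ denoting relative entropy,
\begin{equation}\label{e:KL}
 \Ent F_s=\mathsf H(\mathbb Q\mid\mathbb P)=\mathsf H(\mathbb Q\mid\mathbb G)-\int\log\ell_s\,d\mathbb Q .
\end{equation}

Let $\sigma,\sigma'$ be independent with law $\mu$, and let $k=128$. By Jensen's inequality and a Gaussian integration,
\begin{align*}
 \mathsf H(\mathbb Q\mid\mathbb G)
 &\le\log\int\Big(\frac{d\mathbb Q}{d\mathbb G}\Big)^2d\mathbb G
 =\log\E\big[F(\sigma)F(\sigma')e^{s(\sigma,A\sigma')}\big]\\
 &\le\frac1k\log\E\big[F(\sigma)F(\sigma')e^{ks(\sigma,A\sigma')}\big]
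 \le\frac{2b}k+C(1+Vs^2).
\end{align*}
The last step uses Proposition~\ref{prop:eq}(iv), which applies since $ks\le kL^{-12}$.

The function $y\mapsto\E\log\ell_s(y+B_s)$ is convex and even, so it is minimal at $y=0$. Let $m_r$ be the mean of $\sigma$ under $\nu_{r,R^\top B_r}$. The process $\ell_r(B_r)$ is a martingale, with $d\ell_r=\ell_r(Rm_r,dB_r)$. Therefore
\[
 \int\log\ell_s\,d\mathbb Q\ge\E\log\ell_s(B_s)=-\frac12\int_0^s\E|Rm_r|^2dr .
\]
The vector $m_r$ is an odd function of $B_r$, with derivative $\Sigma R^\top$. By the Gaussian Poincar\'e inequality, \eqref{e:DSS} and Proposition~\ref{prop:eq}(iii),
\[
 \E|m_r|^2\le4dr\sum_{x,y}G_0(x,y)^2\le CVr .
\]
Thus the last term of \eqref{e:KL} contributes at most $CVs^2$.
\end{proof}

\subsubsection{Spectral profile}

Let $\psi(H)=H\min\{(H/V)^{1/2},L^{-60}\}$. This is an increasing function of $H$.

\begin{prop}\label{prop:profile}
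There is a constant $H_0$ such that, if $\phi\ge0$ and $\mu(\phi>0)\le e^{-H}$ with $H\ge H_0$, then $\Ecal(\phi)\ge c\,\psi(H)\mu(\phi^2)$.
\end{prop}

\begin{proof}
We use the truncation method of \cite{BCLS95}. For $j\in\Z$, let
\[
 a_j=\mu(\phi>2^j),\qquad\phi_j=\min\{(2^{-j}\phi-1)_+,1\}.
\]
Then $\phi=\sum_j2^j\phi_j$, and each $\phi_j$ is a nondecreasing function of $\phi$. Hence $\sum_j4^j\Ecal(\phi_j)\le\Ecal(\phi)$. Call $j$ \emph{good} if $a_{j+1}\ge a_j/8>0$. The finite sum $U=\sum_j4^ja_j$ obeys
\[
 \tfrac14\mu(\phi^2)\le U=\sum_j4^{j+1}a_{j+1}\le4\sum_{j\ \rm good}4^ja_j+\tfrac12U .
\]
It therefore suffices to prove that $\Ecal(\phi_j)\ge ca_j\psi(H)$ for good $j$.

Fix a good $j$, and set $H'=\log(1/a_j)\ge H$ and $F=1+\phi_j^2/a_j$. Then
\[
 1\le F\le e^{H'+1},\qquad\mu(F)\le2,\qquad\Ent_\mu F\ge\tfrac18H'-2,\qquad\Ecal(\sqrt F)\le\Ecal(\phi_j)/a_j .
\]
Choose $\eta>0$ with $2C_2\eta^2=\frac1{32}$, and let $s=\min\{\eta(H'/V)^{1/2},t_\circ\}$. If $H_0$ is large, then $s\ge t_*$ and, by Lemma~\ref{lem:defect},
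\[
 \Ent_\mu F-\Ent F_s\ge\tfrac18H'-2-\tfrac1{32}(H'+1)-2C_2-\tfrac1{32}H'\ge\tfrac1{32}H' .
\]
If $s<t_\circ$, then $Vs^2=\eta^2H'$, and the first entry of the minimum in \eqref{e:LS} is at most $C(V/H')^{1/2}$. If $s=t_\circ$, then the second entry equals $L^{60}$. In either case, $\Ecal(\phi_j)\ge ca_j\psi(H')\ge ca_j\psi(H)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mix}]
Let $\lambda(a)$ be the infimum of $\Ecal(\phi)/\Var_\mu\phi$ over nonconstant $\phi\ge0$ with $\mu(\phi>0)\le a$. The theorem of Goel, Montenegro and Tetali \cite[Theorem~1.1]{GMT06} states that \eqref{e:unif} holds once
\[
 \tau\ge\int_{4\min\mu}^{4/\epsilon}\frac{2\,da}{a\lambda(a)} .
\]
Here $\min\mu\ge e^{-CV}$. We use Proposition~\ref{prop:profile} for $a\le e^{-H_0}$. For larger $a$, we use $\lambda(a)\ge1/\trel\ge cV^{-1/2}$, from Theorem~\ref{thm:rel}. The integral is then at most
\[
 CV^{1/2}\log\frac{4e^{H_0}}\epsilon+C\int_{H_0}^{CV}\Big(\frac{V^{1/2}}{H^{3/2}}+\frac{L^{60}}H\Big)dH
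 \le CV^{1/2}\log\epsilon^{-1},
\]
since $d>120$. This proves \eqref{e:unif} and the upper bound on $\tmix$. The lower bound follows from Theorem~\ref{thm:rel} and the general inequality $\tmix\ge\trel\log2$.

The discrete-time kernel is an average of orthogonal projections in $L^2(\mu)$, so its eigenvalues lie in $[0,1]$. Its $L^2$ distance to equilibrium after $n$ steps is therefore at most that of $P_{n/V}$, which gives the upper bound $CV^{3/2}$. Its mixing time is at least $(V\trel-1)\log2$, which gives the lower bound.
\end{proof}

\appendix
\section{Equilibrium estimates}\label{app}

We now prove Proposition~\ref{prop:eq}. On $\Z^d$, let $g_\beta$ be the two-point function, $\chi(\beta)$ the susceptibility, and $m(\beta,h)$ the magnetisation of the plus state in a constant field $h$. For $d\ge5$, it is proved in \cite{Aiz82,AG83}, \cite{AF86} and \cite{DCP25}, respectively, that for $t,h>0$,
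\begin{equation}\label{e:known}
 \chi(\beta_c-t)\le\frac Ct,\qquad m(\beta_c,h)\le Ch^{1/3},\qquad
 g_{\beta_c-t}(x)\le\frac{Ce^{-c\sqrt t|x|}}{(1+|x|)^{d-2}} .
\end{equation}
We also use Gaussian domination \cite{FSS76}: if $(f,\one)=0$, then
\begin{equation}\label{e:GD}
 \mu_{\beta,0}\big(e^{(f,\sigma)}\big)\le\exp\Big(\frac1{2\beta}(f,(-\Delta)^{-1}f)\Big).
\end{equation}
This is usually stated for even $L$. For odd $L$, one uses the reflections that fix one hyperplane of sites and cut one hyperplane of edges. These are reflection positive and every edge is cut by one of them, which is all that the standard proof requires. Let $\omega(k)=2\sum_i(1-\cos k_i)$ be the symbol of $-\Delta$. The second-order term of \eqref{e:GD} is the infrared bound $\hat G(k)\le1/(\beta\omega(k))$ for $k\ne0$.

\subsection{Comparison of the torus with $\Z^d$}

The second inequality below is due to \cite{LPS25}. We prove both by means of double covers, in the spirit of \cite{Ruo12}.

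\begin{lemma}\label{lem:cover}
For constant $h>0$, $\mu_{\beta,h}(\sigma_0)\le m(\beta,h)$. For $\beta<\beta_c$, $\mu_{\beta,0}(\sigma_0\sigma_x)\le\sum_{z\in\Z^d}g_\beta(x+Lz)$.
\end{lemma}

\begin{proof}
A double cover of a finite graph is specified by signs $\varepsilon_{xy}$, equal to $-1$ on the edges that exchange the two sheets. Let $\sigma^1,\sigma^2$ be the spins on the sheets, and let $\xi=\frac12(\sigma^1+\sigma^2)$ and $\zeta=\frac12(\sigma^1-\sigma^2)$. The Boltzmann weight of the cover is
\[
 \exp\Big(2\beta\sum_{\{x,y\}}(\xi_x\xi_y+\varepsilon_{xy}\zeta_x\zeta_y)+2h\sum_x\xi_x\Big).
\]
The set $U=\{x:\xi_x\ne0\}$ has weight $Z_U(2h)Z_{U^c}^\varepsilon(0)$. Here $Z_U$ and $Z_U^\varepsilon$ are the partition functions on $U$ with couplings $2\beta$ and $2\beta\varepsilon_{xy}$, and the argument is the field.

Let $h\geq 0$. By Griffiths' inequalities, $Z_{U\cup\{x\}}(2h)/Z_U(2h)$ is increasing in $U\not\ni x$. Thus $Z_U(2h)$ and $Z_{U^c}(0)$ are log-supermodular in $U$, and the law of $U$ for the trivial cover $\varepsilon\equiv1$ satisfies the FKG inequality. The ratio $Z^\varepsilon_{U^c}(0)/Z_{U^c}(0)$ is the probability, under the free random-cluster measure on $U^c$, that no open cycle has an odd number of negative edges. This event is decreasing and the measure increases with its domain, so the ratio is increasing in $U$. The conditional means of $\xi_x$ and $\xi_x\xi_y$ given $U$ are also increasing in $U$, by Griffiths' inequalities. By the FKG inequality, the means of $\xi_x$ and $\xi_x\xi_y$ are at least their values for the trivial cover.

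By the symmetry between the sheets, this says that passing to a double cover does not decrease the magnetisation, nor, at $h=0$, the two-point function summed over the lifts of one endpoint. Doubling one side of a torus gives a double cover, so we can pass from side $L$ to side $2^jL$.

The magnetisation on a large torus is at most that in a fixed box with plus boundary condition. This gives the first claim. For $\beta<\beta_c$, the GHS inequality gives $m(\beta,h)\le\chi(\beta)h$, so every torus susceptibility is at most $\chi(\beta)$. The torus two-point functions converge pointwise to $g_\beta$, by uniqueness of the Gibbs state. By Scheff\'e's lemma they converge in $\ell^1$, and the second claim follows.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:eq}}

\begin{proof}
(i) By Lemma~\ref{lem:cover} and \eqref{e:known}, $\chi_t\le\chi(\beta_c-t)\le C/t$. Also, for all $h\ge0$,
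\[
 \log\nu_{0,0}(e^{hM})\le V\int_0^hm(\beta_c,h')\,dh'\le CVh^{4/3}.
\]
By Chernoff's bound and symmetry, $\nu_{0,0}(|M|\ge yV^{3/4})\le2e^{-cy^4}$. Hence
\begin{equation}\label{e:M4}
 \nu_{0,0}\big(e^{cM^4/V^3}\big)\le C .
\end{equation}
In particular, $\chi_t\le\chi_0=V^{-1}\nu_{0,0}(M^2)\le CV^{1/2}$.

(ii) Represent $x$ in $[-L/2,L/2]^d$ and apply Lemma~\ref{lem:cover} and \eqref{e:known}. The term $z=0$ gives $S$. The other terms sum to at most $CL^{2-d}\sum_{n\ge1}ne^{-c\sqrt tLn}\le C/(tV)$.

(iii) By (i) and the infrared bound, $0\le\hat G_t(k)\le C\min\{t^{-1},\omega(k)^{-1}\}$. (For $t\ge T/2$ the bound $C/t$ alone implies this.) By Parseval's formula, since $d\ge7$,
\begin{align*}
 \sum_yG_0(x,y)^2&\le\frac{\chi_0^2}V+\frac CV\sum_{k\ne0}\omega(k)^{-2}\le C,\\
 \int_{t_L}^T\Box_t\,dt&\le\frac C{Vt_L^3}+\frac CV\sum_{k\ne0}\omega(k)^{-3}\le C .
\end{align*}

(iv) Write $(\sigma,A\sigma')=4dMM'/V+(\sigma_\perp,A\sigma_\perp')$, where $\perp$ denotes the component orthogonal to $\one$. By the Cauchy--Schwarz inequality, it suffices to treat the two terms separately, with $2\lambda$ in place of $\lambda$. For the first, we use \eqref{e:M4} and
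\[
 8d\lambda|MM'|/V\le c(M^4+M'^4)/V^3+CV\lambda^2 .
\]
For the second, let $\mathcal G$ be the inverse of $-\Delta$ on $\one^\perp$, and let $\varphi$ be a centred Gaussian field with covariance $\mathcal G$. We apply \eqref{e:GD} to $\sigma$, linearise the resulting square, and apply \eqref{e:GD} to $\sigma'$. This gives
\[
 \E e^{2\lambda(\sigma_\perp,A\sigma_\perp')}
 \le\E e^{C\lambda^2(\sigma',\mathcal G\sigma')}
 \le\E e^{C\lambda^2(\varphi,\mathcal G\varphi)}
 =\prod_{k\ne0}\big(1-2C\lambda^2\omega(k)^{-2}\big)^{-1/2}.
\]
For $\lambda\le cL^{-2}$, the product is at most $\exp(C\lambda^2\sum_{k\ne0}\omega(k)^{-2})\le e^{CV\lambda^2}$.

(v) We follow \cite{Aiz82}. The tree diagram bound of that paper states that, in zero field, $\kappa_4(x_1,\dots,x_4)\ge-2\sum_w\prod_ig_\beta(x_i-w)$. Inserted into the formula for the derivative of the susceptibility, it gives, for $\beta<\beta_c$,
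\[
 \chi'(\beta)\ge2d\chi(\beta)^2\big(1-(g_\beta*g_\beta)(e_1)\big).
\]
Let $\hat D(k)=d^{-1}\sum_i\cos k_i$. We use monotonicity in $\beta$, the infrared bound, the bound $2d\beta_c\ge1$, and the Cauchy--Schwarz inequality. With normalised integrals over $[-\pi,\pi]^d$, we obtain
\[
 (g_\beta*g_\beta)(e_1)\le\int\frac{|\hat D|}{(1-\hat D)^2}\le(2d)^{-1/2}\Big(\int(1-\hat D)^{-4}\Big)^{1/2}.
\]
For $d\ge9$, $\hat D$ is the average of the corresponding functions of nine of the coordinates. By convexity, the last integral is at most its finite value for $d=9$. Thus $(g_\beta*g_\beta)(e_1)\le\frac13$ for large $d$. Integration of $-(1/\chi)'\ge\frac43d$ up to $\beta_c$ gives $4d\chi(\beta_c-t)\le3/t$, and Lemma~\ref{lem:cover} transfers this to $\chi_t$.
\end{proof}

\end{document}
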